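# Two-sided heat kernel estimates for symmetric jump processes without scaling conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove matching upper and lower heat kernel bounds, for all times, for every symmetric jump process on $\mathbb R^d$ whose jump kernel is comparable to a radially non-increasing Lévy density. No scaling, doubling, moment or regularity condition is imposed, and a diffusion part is allowed. The constants depend only on the dimension and the comparability constant. This extends Aronson's comparison theorem from Brownian motion to all isotropic unimodal Lévy processes. As a special case, it removes the assumption "lower scaling index greater than one" from the main theorem of Bae, Kang, Kim and Lee.

## 1. Introduction

Let $\kappa\ge0$, and let $j:(0,\infty)\to[0,\infty)$ be non-increasing and right-continuous, with
$$\int_{\mathbb R^d}(1\wedge|z|^2)\,j(|z|)\,dz<\infty,\qquad(\kappa,j)\ne(0,0).$$
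Such pairs are exactly the Gaussian variances and Lévy densities of the non-trivial isotropic unimodal Lévy processes [W].

Fix $\Lambda\ge1$. Let $a(x)$ be a measurable symmetric matrix and $J(x,y)$ a measurable symmetric kernel with
$$\Lambda^{-1}\kappa\,\mathrm{Id}\le a(x)\le\Lambda\kappa\,\mathrm{Id},\qquad \Lambda^{-1}j(\Lambda|x-y|)\le J(x,y)\le\Lambda\, j(|x-y|/\Lambda).\tag{1.1}$$
Consider the closed form
$$\mathcal E(f)=\frac12\int a\nabla f\cdot\nabla f\,dx+\frac12\iint(f(x)-f(y))^2J(x,y)\,dx\,dy.$$
Its domain consists of all $f\in L^2$ for which it is finite, with $f\in H^1$ required when $\kappa>0$. We study the kernel $p(t,x,y)$ of its semigroup $P_t$.

### 1.1 Previous results

For $j=0$, the two-sided Gaussian bounds are due to Aronson [A].

Next let $\kappa=0$ and $J(x,y)\asymp|x-y|^{-d}/\psi(|x-y|)$, where $\psi$ is non-decreasing and, for some $0<\beta_1\le\beta_2$,
$$c\Big(\frac Rr\Big)^{\beta_1}\le\frac{\psi(R)}{\psi(r)}\le C\Big(\frac Rr\Big)^{\beta_2}\quad(r\le R),\qquad \int_0^1\frac{s\,ds}{\psi(s)}<\infty.\tag{1.2}$$
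Chen and Kumagai [CK1] settled the case $\beta_2<2$. Following Mimica's work on subordinate Brownian motions [Mi], Bae, Kang, Kim and Lee [BKKL1] allowed any $\beta_2$, using the scale function
$$\Phi(r)=r^2\Big/\Big(2\int_0^r\frac{s\,ds}{\psi(s)}\Big).$$
Their Theorem 1.2 gives a continuous kernel, the upper bound in (1.6) below, and a lower bound without the exponential term. Their main theorem gives matching bounds, with the exponent $r/\mathscr K^{-1}(t/r)$, where $r=|x-y|$ and $\mathscr K(s)=\sup_{b\le s}\Phi(b)/b$. It assumes that $\Phi$ has lower scaling index $\delta>1$, near zero for bounded times and near infinity for large times.

Later and related work covers the following cases.

* The papers [BKKL2] and [CKW] extend the theory to metric measure spaces. They keep both scaling bounds on $\psi$, and their matching exponential terms still require an index greater than one.
* Finite-range kernels, exponentially tempered kernels and diffusions with jumps are treated in [CKK1, CKK2, CK2, CKKW], under scaling conditions on the small jumps.
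* For isotropic unimodal Lévy processes, two-sided bounds are known under scaling conditions [BGR], and for certain classes with a low intensity of small jumps [GRT, ChKK].

To my knowledge, no two-sided estimate covering every $j$ was known, even in the translation-invariant case. The authors of [GRT] remark that a unified estimate may be difficult to find already for slowly varying symbols.

### 1.2 New results

Write $j$ as a mixture of indicators of balls:
$$j(r)=\int_{(r,\infty)}s^{-d}\,\mu(ds),\qquad\mu(ds)=-s^d\,dj(s).$$
Then $\int(1\wedge s^2)\,\mu(ds)<\infty$. For $v>0$ put $s(v)=\inf\{r>0:\mu((r,\infty))\le v\}$. This function is non-increasing, and $s(v)>r$ if and only if $v<\mu((r,\infty))$. Hence
$$j(r)=\int_{\{v:\,s(v)>r\}}s(v)^{-d}\,dv.\tag{1.3}$$
Define
$$\sigma_v^2=\kappa+\int_v^\infty s(w)^2dw,\qquad \Theta_v(\lambda)=\frac{\kappa\lambda^2}2+\int_v^\infty\big(\cosh(\lambda s(w))-1\big)dw,$$
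$$I_v(t,r)=\sup_{\lambda\ge0}\{\lambda r-t\Theta_v(\lambda)\}\qquad(r\in\mathbb R).$$
Note that $I_v(t,r)=0$ for $r\le0$. With $V=\{v>0:\sigma_v>0\}$, set
$$\boxed{\,H(t,r)=\int_V\frac{\exp\big(-I_v(t,\,r-s(v))\big)}{\big(s(v)^2+t\sigma_v^2\big)^{d/2}}\;te^{-tv}\,dv.\,}$$

**Theorem 1.** *Assume (1.1). Then $P_t$ has a kernel $p(t,x,y)$, except that when $\kappa=0$ and $\int j(|z|)dz<\infty$ there is also the no-jump term $e^{-t\int J(x,y)dy}f(x)$ in $P_tf(x)$.*

*There is $B_0=B_0(d,\Lambda)\geq 1$, and for each $B\ge B_0$ a constant $C=C(d,\Lambda,B)$, such that for every $t>0$ and almost every $(x,y)$,*
$$C^{-1}H(Bt,B|x-y|)\le p(t,x,y)\le C\,H(t/B,|x-y|/B).\tag{1.4}$$

Let $q(t,|x-y|)$ be the kernel of the Lévy process, that is, the kernel for $a=\kappa\,\mathrm{Id}$ and $J=j(|x-y|)$. Applying (1.4) to both $p$ and $q$ gives the following.

**Corollary 2.** *There are $B$ and $C$, depending only on $d$ and $\Lambda$, such that for every $t>0$ and almost every $(x,y)$,*
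$$C^{-1}q(Bt,B|x-y|)\le p(t,x,y)\le C\,q(t/B,|x-y|/B).$$

The estimate simplifies when $j$ is doubling. Put
$$K(\ell)=\ell^{-2}\Big(\kappa+\int_{|z|<\ell}|z|^2j(|z|)\,dz\Big),\qquad h(\ell)=K(\ell)+\int_{|z|\ge\ell}j(|z|)\,dz,$$
and, with $\sup\emptyset=0$,
$$F_\alpha(t,r)=\sup_{\ell\ge r}\ tj(\ell)e^{-\alpha th(\ell)}+\sup_{\ell:\ tK(\ell)\ge1}\ \ell^{-d}e^{-\alpha th(\ell)-\alpha r^2/\ell^2}.\tag{1.5}$$

**Theorem 3.** *Assume (1.1) and $j(r)\le Dj(2r)$ for all $r>0$. There is $C=C(d,\Lambda,D)$ such that for every $t>0$ and almost every $(x,y)$,*
$$C^{-1}F_C(t,|x-y|)\le p(t,x,y)\le CF_{1/C}(t,|x-y|).$$

**Corollary 4.** *Let $\kappa=0$ and $J(x,y)\asymp|x-y|^{-d}/\psi(|x-y|)$, and assume only that $\psi$ is non-decreasing and satisfies (1.2). Then for all $t>0$ and all $x,y$, with $r=|x-y|$,*
$$p(t,x,y)\asymp\Phi^{-1}(t)^{-d}\wedge\left(\frac t{r^d\psi(r)}+\Phi^{-1}(t)^{-d}\exp\Big(-\frac{c\,r^2}{\Phi^{-1}(t)^2}\Big)\right),\tag{1.6}$$
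*with different values of $c$ in the upper and lower bounds.*

Thus neither the hypothesis $\delta>1$ nor the function $\mathscr K$ is needed in [BKKL1]. There, (1.6) was obtained assuming both that $\delta>1$ and that $\lambda\mapsto1/\Phi(\lambda^{-1/2})$ is a Bernstein function.

**Example.** Let $j(r)=r^{-d}(1+r)^{-\alpha}$ with $0<\alpha<2$, which violates (1.2). Here $K$ is bounded and $h(\ell)\asymp\log(1+\ell^{-\alpha})$. For any measurable symmetric $J\asymp j$, small $t$ and $r\le1/2$, Theorem 3 gives
$$c\,t\,r^{-d+Ct}\le p(t,x,y)\le C\,t\,r^{-d+ct}.$$
So the results cover unbounded heat kernels. Taking $J=\Lambda j$ with $\Lambda$ large, so that $p=q(\Lambda t,r)$, shows that the dilation of time in Corollary 2 cannot be omitted.

### 1.3 Method

We label every jump by an index $v$ and decompose paths according to the jump with the largest radius $s(v)$. That jump supplies a density, so the rest of the path needs only estimates for probabilities of balls.

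The main new step is Proposition 6, a displacement bound with a universal constant. We prove it by a bootstrap that needs no on-diagonal heat kernel bound.

Several tools are borrowed:

* Meyer's decomposition, as used for heat kernels in [BGK];
* comparison of mass concentration by symmetrization (see [FPV] for nonlocal equations), and Esseen's Fourier method [E];
* Davies' exponential weights [D];
* Nash's logarithmic argument [N, FS], and Cramér's exponential tilting.

The versions we need are proved below.

## 2. Finite systems

In Sections 2–5, the positive constants $c,C$ depend only on $d$, $\Lambda$ and any parameters explicitly named. We write $B_\ell=B(0,\ell)$.

A *system* consists of a bounded interval $S$, a non-increasing function $s:S\to(0,\infty)$, and jointly Borel symmetric kernels $k_v(x,y)$, $v\in S$, with
$$\Lambda^{-1}s(v)^{-d}\mathbf 1_{\{|x-y|<s(v)/\Lambda\}}\le k_v(x,y)\le\Lambda s(v)^{-d}\mathbf 1_{\{|x-y|<\Lambda s(v)\}}.\tag{2.1}$$
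It is *non-trivial* if $|S|>0$, and it has *range at most $\rho$* if $s\le\rho$ on $S$. The class of systems is invariant under translations and under the rescaling $s\to s/R$, $k_v\to R^dk_v(R\,\cdot,R\,\cdot)$.

Put $J=\int_Sk_v\,dv$. Since $c\le\int k_v(x,y)dy\le C$, the operator
$$Lf(x)=\int(f(y)-f(x))J(x,y)\,dy$$
is bounded. It generates a jump process $X$ with bounded rates, defined from every starting point. The transition kernel $P_t(x,dy)$ is symmetric with respect to Lebesgue measure. It consists of an atom at $x$ and a density $p_t(x,\cdot)$.

Let $\mu$ be the image under $s$ of Lebesgue measure on $S$, and put
$$\sigma^2=\int s^2d\mu,\qquad\chi(\ell)=\int\Big(1\wedge\frac{s^2}{\ell^2}\Big)d\mu,\qquad\Theta(\lambda)=\int(\cosh\lambda s-1)\,d\mu,$$
$$I(t,r)=\sup_{\lambda\ge0}\{\lambda r-t\Theta(\lambda)\}.$$
The function $I$ is non-negative, non-increasing in $t$ and non-decreasing in $r$. The following facts are immediate from the definitions:
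$$\chi\text{ is non-increasing},\qquad\ell^2\chi(\ell)\text{ is non-decreasing},\qquad\chi(1/\lambda)\le2\Theta(\lambda);\tag{2.2}$$
$$\Theta(\lambda)\ge\sigma^2\lambda^2/2,\qquad\text{and}\qquad\Theta(\lambda)\le\sigma^2\lambda^2\ \text{ if the range is at most }1/\lambda;\tag{2.3}$$
$$b\,\Theta(\lambda)\le\Theta(\sqrt b\lambda),\qquad I(bt,\sqrt b\,r)\ge I(t,r),\qquad I(bt,br)=bI(t,r)\qquad(b\ge1).\tag{2.4}$$

**Splitting.** Partition $S$ into two intervals $S_1,S_2$, and mark the objects belonging to the two subsystems by $1$ and $2$. *Splitting at $\ell$* means taking $S_1=\{s\le\ell\}$. In that case
$$\sigma_1^2\le\ell^2\chi(\ell),\qquad|S_2|\le\chi(\ell).\tag{2.5}$$
For any such partition, let $\bar P_t$ be the semigroup of $X^1$ killed at rate $\int J_2(x,y)dy$. Then
$$e^{-Ct|S_2|}P^1_t\le\bar P_t\le e^{-ct|S_2|}P_t^1.\tag{2.6}$$
Identifying kernels with integral operators, the Dyson series reads
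$$P_t=\sum_{m\ge0}\ \int_{t_0+\dots+t_m=t}\bar P_{t_0}J_2\bar P_{t_1}\cdots J_2\bar P_{t_m}\,dt_1\cdots dt_m.\tag{2.7}$$
All terms are non-negative, and the $m$-th simplex has volume $t^m/m!$. In particular $P_t\ge\bar P_t$.

## 3. Concentration and displacement

**Lemma 5.** *There is $C_1$ such that, for every system, every $x$ and every Borel set $E$ with $|E|\le|B_\ell|$,*
$$P_t(x,E)\le C_1(t\chi(\ell))^{-d/2}.$$

*Proof.* Let $g(z)=\Lambda^{-1}\int s^{-d}\mathbf 1_{\{|z|<s/\Lambda\}}\mu(ds)$ and $\alpha=\int g$. The function $g$ is symmetric decreasing, and $J(x,y)\ge g(x-y)$. Choose $\beta>0$ larger than the total jump rate of the kernel $J(x,y)-g(x-y)$. Then
$$Lf=g*f+\beta Tf-(\alpha+\beta)f$$
for a symmetric Markov operator $T$.

For $f\ge0$ and symmetric decreasing $F$, write $f\prec F$ if $\int fw\le\int_BF$ whenever $0\le w\le1$ and $B$ is the centred ball with $|B|=\int w<\infty$. This relation is additive.

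Suppose $f\prec F$. Then $Tf\prec F$, because $0\le Tw\le1$ and $\int Tw=\int w$. Also $g*f\prec g*F$. Indeed, with $f^*$ denoting the symmetric decreasing rearrangement,
$$\int w\,(g*f)\le\int w^*(g*f^*)\le\int_Bg*f^*=\int f^*(g*\mathbf 1_B)\le\int F\,(g*\mathbf 1_B)=\int_Bg*F.$$
The first step is the Riesz rearrangement inequality [LL, Theorem 3.7]. The second holds because $g*f^*$ is symmetric decreasing. The last inequality follows by writing $g*\mathbf 1_B$ as a mixture of indicators of centred balls.

Let $Q_t$ be the convolution semigroup with Lévy density $g$. Expanding the exponentials gives $P_t\mathbf 1_E\prec Q_t\mathbf 1_{B_\ell}$. Hence $\|P_t\mathbf 1_E\|_\infty\le\|Q_t\mathbf 1_{B_\ell}\|_\infty$.

By (2.2), the exponent of $Q_t$ satisfies
$$\Psi(\xi)=\int(1-\cos\xi\cdot z)\,g(z)\,dz\ge c\chi(1/|\xi|)\ge c\chi(\ell)(1\wedge\ell^2|\xi|^2).$$
Bound $\mathbf 1_{B_\ell}$ by $2e^{-|z|^2/(2\ell^2)}$ and use Fourier inversion:
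$$\|Q_t\mathbf 1_{B_\ell}\|_\infty\le C\ell^d\int e^{-\ell^2|\xi|^2/2-t\Psi(\xi)}d\xi\le C(t\chi(\ell))^{-d/2}.$$

This proves the bound for almost every $x$. For arbitrary $x$, the position after the first jump has a density and is independent of the time of that jump. Therefore
$$P_t(x,E)\le e^{-ct|S|}+\sup_{t/2\le u\le t}\|P_u\mathbf 1_E\|_\infty.$$
Since $|S|\ge\chi(\ell)$, the lemma follows. ∎

Suppose the range is at most $\rho$, and put $R=(\rho^2+t\sigma^2)^{1/2}$. Then $\chi(\rho)=\sigma^2/\rho^2$. Cutting any set $E$ into pieces of measure at most $|B_\rho|$ gives $P_t(x,E)\le CR^{-d}(|E|+\rho^d)$. Integrating over level sets, we get for $f\ge0$
$$\sup P_tf\le CR^{-d}\|f\|_*,\qquad\text{where }\ \|f\|_*=\|f\|_1+\rho^d\sup f.\tag{3.1}$$

**Proposition 6.** *There is $A=A(d,\Lambda)\ge1$ with the following property. If a system has range at most $R$ and $t\sigma^2\le R^2$, then $\mathbb E^x|X_t-x|\le AR$ for all $x$.*

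*Proof.* For $N\ge1$, let $A_N$ be the supremum of $R^{-1}\mathbb E^x|X_t-x|$ over all systems and all $x,t,R$ that satisfy the hypotheses and also $t|S|\le N$. Counting jumps shows that $0<A_N\le CN<\infty$. It suffices to prove $A_N\le A_N/2+C$ with $C$ independent of $N$.

Take an admissible non-trivial system and rescale so that $R=1$. Fix $M\ge1$ with $C_1M^{-d/2}\le1/10$. For $\varepsilon\in(0,1)$ to be chosen, put
$$\tau=t\wedge\frac M{\chi(\varepsilon)}.$$

*Step 1: up to time $\tau$.* Split at $\varepsilon$. By (2.5), $\tau\sigma_1^2\le M\varepsilon^2$ and $\tau|S_2|\le M$. The definition of $A_N$, applied to subsystem 1 with $R=\varepsilon\sqrt M$, gives
$$\mathbb E^z|X^1_u-z|\le A_N\varepsilon\sqrt M\qquad(u\le\tau,\ z\in\mathbb R^d).$$
Every jump has length at most $\Lambda$. So (2.7) and the triangle inequality give
$$\mathbb E^x|X_\tau-x|\le\sum_{m\ge0}\frac{(CM)^m}{m!}\Big((m+1)A_N\varepsilon\sqrt M+m\Lambda\Big)\le C'(\varepsilon A_N+1),$$
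where $C'\ge1$ does not depend on $\varepsilon$. Fix $\varepsilon=1/(100C')$. Then
$$\mathbb E^x|X_\tau-x|\le A_N/100+C.\tag{3.2}$$
This suffices if $\tau=t$. From now on assume $\tau\chi(\varepsilon)=M$.

*Step 2: the exceptional part.* Put
$$f=p_\tau(x,\cdot),\qquad E=\{x\}\cup\{f>1/|B_\varepsilon|\},\qquad b=A_N/10,\qquad G=B(x,b)\setminus E.$$
Since $|E|\le|B_\varepsilon|$, Lemma 5 gives $P_\tau(x,E)\le1/10$. By (3.2) and Markov's inequality, $P_\tau(x,G^c)\le1/5+C/A_N$. The Markov property at time $\tau$ now yields
$$\mathbb E^x\big[|X_t-x|;\,X_\tau\notin G\big]\le\mathbb E^x|X_\tau-x|+A_NP_\tau(x,G^c)\le0.21A_N+C.\tag{3.3}$$

*Step 3: the regular part.* Let $\varphi(z)=(|z-x|-b)_+$. The operator $L_\varphi=e^\varphi Le^{-\varphi}$ is bounded on $L^2$, and
$$\langle L_\varphi w,w\rangle=\langle Lw,w\rangle+\iint\big(\cosh(\varphi(y)-\varphi(z))-1\big)w(y)w(z)J(y,z)\,dy\,dz\le C\sigma^2\|w\|_2^2.$$
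Since $t\sigma^2\le1$ and $\varphi=0$ on $G$, it follows that
$$\|e^\varphi P_{t-\tau}(f\mathbf 1_G)\|_2\le C\|f\mathbf 1_G\|_2\le C|B_\varepsilon|^{-1/2}\le C.$$
The function $P_{t-\tau}(f\mathbf 1_G)$ is the density of $X_t$ on the event $\{X_\tau\in G\}$. For $|z-x|>2b$ we have $\varphi(z)\ge|z-x|/2$. By Cauchy–Schwarz,
$$\mathbb E^x\big[|X_t-x|;\,X_\tau\in G\big]\le2b+C\Big(\int|z|^2e^{-|z|}dz\Big)^{1/2}\le0.2A_N+C.$$
Add (3.3) and take the supremum to obtain $A_N\le A_N/2+C$. ∎

**Lemma 7.** *There is $C_2\ge\Lambda$ such that, for every system of bounded range and all $x$, $t\ge0$ and $\lambda\ge0$,*
$$\mathbb E^xe^{\lambda|X_t-x|}\le4e^{t\Theta(C_2\lambda)}.$$

*Proof.* First suppose that the range is at most $R$ and $t\sigma^2\le R^2$. Let $T$ be the exit time from $B(x,10AR)$. By Proposition 6 and the strong Markov property,
$$\tfrac12\,\mathbb P^x(T\le t)\le\mathbb P^x(|X_t-x|\ge8AR)\le\tfrac18.$$
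Put $A'=10A+\Lambda$. Jumps have length at most $\Lambda R$, so iteration gives $\mathbb P^x(|X_t-x|\ge mA'R)\le4^{-m}$. Therefore
$$\mathbb E^x\,2^{|X_t-x|/(A'R)}\le\sum_{m\ge0}2^{m+1}4^{-m}=4.$$

For a general system and $\lambda>0$, split at $R=(\log2)/(A'\lambda)$. Cut $[0,u]$ into intervals of length at most $R^2/\sigma_1^2$. The bound just proved gives
$$\mathbb E^ze^{\lambda|X_u^1-z|}\le4^{1+u\chi(R)}\le4e^{Cu\Theta(\lambda)}.$$
Since $\lambda R$ is a positive constant, we also have
$$\int e^{\lambda|w-z|}J_2(z,w)\,dw\le C\int_{s>R}e^{\Lambda\lambda s}\mu(ds)\le C\Theta(\Lambda\lambda).$$
Inserting both bounds in (2.7) gives $\mathbb E^xe^{\lambda|X_t-x|}\le4e^{Ct\Theta(\Lambda\lambda)}$. Now apply (2.4). ∎

## 4. Lower bounds for balls

**Lemma 8.** *There is $C_0\ge1$ with the following property. For all $b\ge1$ and $\eta>0$ there is $c=c(b,\eta)$ such that, if $R=\sigma\sqrt t>0$ and the range is at most $R/C_0$, then for all $x$,*
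$$\big|\{z\in B(x,bR):p_t(x,z)<cR^{-d}\}\big|\le\eta R^d.$$

*Proof.* Normalize so that $R=1$ and $x=0$, and put $\tau=t/2$. Then $\tau\chi(1/C_0)=C_0^2/2$. Choose $C_0$ so that $C_1(C_0^2/2)^{-d/2}\le1/8$.

By Proposition 6, $P_\tau(0,B_{2A})\ge1/2$. Let
$$E=\{z\in B_{2A}:p_\tau(0,z)\ge1/(8|B_{2A}|)\}.$$
Then $P_\tau(0,E\cup\{0\})\ge3/8$, so Lemma 5 forces $|E|>|B_{1/C_0}|$. By symmetry, $p_t(0,\cdot)\ge cP_\tau\mathbf 1_E$ almost everywhere.

Let $\phi(z)=2^{-d}\exp(-\sum_i|z_i|)$. By Chebyshev's inequality it is enough to prove
$$\int\phi\,\log\frac2{P_\tau\mathbf 1_E}\le C.\tag{4.1}$$

*A Poincaré inequality.* The product exponential law satisfies $\operatorname{Var}_\phi F\le4\int\phi|\nabla F|^2$; see [BL]. Let $F$ be bounded, let $s=s(v)\le1$, and let $F_s$ be a smooth mollification of $F$ at radius $s/\Lambda$. Then
$$|F(z)-F_s(z)|^2+s^2|\nabla F_s(z)|^2\le Cs^{-d}\int_{|w-z|<s/\Lambda}(F(w)-F(z))^2dw.$$
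Hence $s^2\operatorname{Var}_\phi F\le C\iint\phi(z)(F(w)-F(z))^2k_v(z,w)\,dz\,dw$. Integrating in $v$ gives
$$\sigma^2\operatorname{Var}_\phi F\le C\iint\phi(z)(F(w)-F(z))^2J(z,w)\,dz\,dw.\tag{4.2}$$

*Nash's argument.* For $\delta\in(0,1)$ and $\theta\in[0,1]$, put
$$u_\theta=\delta+P_{\theta\tau}\mathbf 1_E,\qquad G(\theta)=\int\phi\log u_\theta.$$
Write $\Delta=\log u_\theta(w)-\log u_\theta(z)$ and $\beta=\frac12\log(\phi(z)/\phi(w))$. Symmetrizing in $(z,w)$ gives
$$G'(\theta)=\tau\iint\sqrt{\phi(z)\phi(w)}\,\big(\cosh(\Delta+\beta)-\cosh\beta\big)J(z,w)\,dz\,dw.$$
Where $J>0$, we have $|\beta|\le C|z-w|\le C$. Thus $\phi(w)\asymp\phi(z)$ there, and
$$\cosh(\Delta+\beta)-\cosh\beta\ge\Delta^2/4-C|z-w|^2.$$
Since $\tau\sigma^2=1/2$, inequality (4.2) yields $G'\ge c\operatorname{Var}_\phi(\log u_\theta)-C$.

By symmetry and Proposition 6, $\int_{B_{4A}}P_{\theta\tau}\mathbf 1_E\ge|E|/2$. Also $P_{\theta\tau}\mathbf 1_E\le1$. So there is a constant $c_1$ such that $u_\theta\ge c_1$ on a subset of $B_{4A}$ of measure at least $c_1$. With $y=\log c_1-G$, this gives $\operatorname{Var}_\phi(\log u_\theta)\ge c\,y_+^2$, and hence
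$$y'\le C-c\,y_+^2\quad\text{on }[0,1].$$
If $y\le\sqrt{2C/c}$ at some time, this remains true afterwards. Otherwise $y'\le-cy^2/2$ throughout, and $y(1)\le2/c$. So $G(1)$ is bounded below uniformly in $\delta$. Letting $\delta\downarrow0$ proves (4.1). ∎

In particular, under the hypotheses of Lemma 8,
$$|x-y|\le bR\quad\Longrightarrow\quad P_t(x,B(y,R/b))\ge c(b).\tag{4.3}$$

**Lemma 9.** *For every system and all $x$, $t\geq0$ and $\ell>0$, we have $P_t(x,B(x,\ell))\ge ce^{-Ct\chi(\ell)}$.*

*Proof.* Put $R_0=\ell/(2A)$ and split at $R_0/(2C_0)$. By (2.2), (2.5) and (2.6), we have $P_t\ge e^{-Ct\chi(\ell)}P^1_t$ and $\sigma_1^2\le\ell^2\chi(\ell)$.

If $t\sigma_1^2\le R_0^2$, Proposition 6 gives $P_t^1(x,B(x,\ell))\ge1/2$.

Otherwise let $m=\lceil t\sigma_1^2/R_0^2\rceil\le Ct\chi(\ell)$. Then $\sigma_1\sqrt{t/m}\in[R_0/2,R_0]$. By (4.3), $P^1_{t/m}(z,B(x,\ell))\ge c$ for every $z\in B(x,\ell)$. Hence $P^1_t(x,B(x,\ell))\ge c^m$. ∎

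**Lemma 10.** *Let $\varepsilon\in(0,1)$. Consider a non-trivial system of range at most $\rho$, and put $R=(\rho^2+t\sigma^2)^{1/2}$ and $r=|x-y|$. With constants depending also on $\varepsilon$,*
$$P_t(x,B(y,\varepsilon R))\ge c\exp\big(-I(t,Cr-\rho)\big).$$

*Proof.* If $r\le\varepsilon R/2$, use Lemma 9 with $\ell=\varepsilon R/2$, for which $t\chi(\ell)\le4/\varepsilon^2$.

Now let $r>\varepsilon R/2$. The function $\Theta(\lambda)/\lambda$ increases continuously from $0$ to $\infty$, so there is $\lambda>0$ with
$$t\Theta(\lambda)=\lambda r=:n.$$
If $\lambda R\le1$, then (2.3) gives $\lambda r\le\lambda^2R^2$. So in all cases
$$\lambda\ge\frac\varepsilon{2R},\qquad n\ge\frac{\varepsilon^2}4.$$
We have $I(t,(1+C)r)\ge Cn$ for every $C$, and $\rho<2r/\varepsilon$. It therefore suffices to prove the lower bound $ce^{-Cn}$.

Split at $\ell=\varepsilon/(4C_0\lambda)$. By (2.2) and (2.5),
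$$t|S_2|\le t\chi(\ell)\le Cn.\tag{4.4}$$
At least one of $t\Theta_1(\lambda)$ and $t\Theta_2(\lambda)$ is at least $n/2$.

*Case 1: $t\Theta_1(\lambda)\ge n/2$.* By (2.3), $n/2\le t\sigma_1^2\lambda^2\le2n$. Put $m=\lceil n\rceil\le5n/\varepsilon^2$ and $R_1=\sigma_1\sqrt{t/m}$. Then
$$C_0\ell=\frac\varepsilon{4\lambda}\le R_1\le\frac2\lambda,\qquad\frac rm\le\frac{4R_1}\varepsilon,\qquad\frac{\varepsilon^2R_1}4\le\varepsilon R.$$
Apply (4.3) successively, with time step $t/m$, to the balls of radius $\varepsilon^2R_1/4$ centred at $x+\frac im(y-x)$ for $1\le i\le m$. This gives $P_t^1(x,B(y,\varepsilon R))\ge c^m$. Conclude by (2.6) and (4.4).

*Case 2: $t\Theta_2(\lambda)\ge n/2$.* Now $\ell<\rho$, and
$$M:=t\int e^{\lambda s}\mu_2(ds)\ge n/2.$$
Put $b=\varepsilon/(10\Lambda)$. In (2.7), keep only the paths that obey two rules.

* Each factor $\bar P_{t_i}$ moves the point by less than $b\ell$. By Lemma 9 and (2.6), this has weight at least $ce^{-Ct_i\chi(\ell)}$.
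* A jump from $z$ with index $v\in S_2$ and radius $s=s(v)$ lands in $B(z',bs)$. Here $z'$ is the point of the segment $[z,y]$ at distance $|z-y|\wedge4bs$ from $z$. Since $5bs<s/\Lambda$, this has $k_v$-weight at least $c$.

After the first factor, the distance to $y$ is at most $r+b\rho$. A jump of radius $s$, together with the next factor, changes a distance $r_0$ into a distance at most
$$(r_0-4bs)_++2bs\le\max\{r_0-2bs,\ 2b\rho\}.$$
So if the radii sum to at least $r':=r/(2b)$, the final distance is at most $2b\rho<\varepsilon R$. With (4.4), this gives
$$P_t(x,B(y,\varepsilon R))\ge ce^{-Cn}\sum_{m\ge1}\frac{(ct)^m}{m!}\,\mu_2^{\otimes m}\{s_1+\dots+s_m\ge r'\}.\tag{4.5}$$

Let $\xi_1,\xi_2,\dots$ be independent with law $M^{-1}te^{\lambda s}\mu_2(ds)$, and let $T$ be the first $m$ with $\xi_1+\dots+\xi_m\ge r'$. Since $\ell<\xi_i\le\rho$,
$$T\le1+r'/\ell\le Cn,\qquad\lambda(\xi_1+\dots+\xi_T)\le\lambda(r'+\rho)\le Cn.$$
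Restrict the $m$-th term of (4.5) to the event $\{T=m\}$. The sum is then at least
$$\mathbb E\Big[\frac{(cM)^T}{T!}\,e^{-\lambda(\xi_1+\dots+\xi_T)}\Big]\ge e^{-Cn}\,\mathbb E\big[(cM/T)^T\big]\ge e^{-C'n},$$
because $M/T$ is bounded below and $T\le Cn$. ∎

## 5. Theorem 1 for finite systems

**Proposition 11.** *Consider a non-trivial system of range at most $\rho$. Let $k$ be a symmetric kernel satisfying (2.1) with $\rho$ in place of $s(v)$. For $u,u'\geq0$ with $u+u'=t>0$, put*
$$W_{u,u'}(x,y)=\iint P_u(x,dz)\,k(z,w)\,P_{u'}(y,dw).$$
*Let $R=(\rho^2+t\sigma^2)^{1/2}$ and $r=|x-y|$. Then*
$$W_{u,u'}(x,y)\le CR^{-d}e^{-I(t,\,r/C-\rho)}.$$
*If $u,u'\ge t/3$, then also*
$$W_{u,u'}(x,y)\ge cR^{-d}e^{-I(t,\,Cr-\rho)}.$$

*Proof of the upper bound.* By symmetry, assume $u\ge t/2$. Put
$$f(z)=\int k(z,w)P_{u'}(y,dw),\qquad F=P_{u/2}f.$$
Then $W_{u,u'}(x,y)=P_{u/2}F(x)$. Since $\|f\|_*\le C$, estimate (3.1) gives $\sup F\le CR^{-d}$.

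Fix $\lambda\ge0$ and let $\omega(z)=e^{\lambda|z-y|}$. By Lemma 7,
$$\|\omega f\|_*\le Ce^{\Lambda\lambda\rho+u'\Theta(C_2\lambda)},\qquad\|\omega F\|_*\le4e^{(u/2)\Theta(C_2\lambda)}\|\omega f\|_*.$$
The second inequality uses $\omega(z)\le e^{\lambda|z-w|}\omega(w)$ and, for the $L^1$ norm, the symmetry of $P_{u/2}$.

Let $U=B(y,r/2)$. By Lemma 7 and (3.1) respectively,
$$P_{u/2}(F\mathbf 1_U)(x)\le CR^{-d}\,\mathbb P^x(|X_{u/2}-x|\ge r/2)\le CR^{-d}e^{-\lambda r/2+t\Theta(C_2\lambda)},$$
$$P_{u/2}(F\mathbf 1_{U^c})(x)\le CR^{-d}e^{-\lambda r/2}\|\omega F\|_*\le CR^{-d}e^{-\lambda r/2+\Lambda\lambda\rho+t\Theta(C_2\lambda)}.$$
Since $C_2\ge\Lambda$, optimizing over $\lambda$ gives the bound $CR^{-d}\exp(-I(t,r/(2C_2)-\rho))$.

*Proof of the lower bound.* We use Lemma 10 at times $\tau\in[t/6,t]$. For such times, (2.4) gives $I(\tau,Cr-\rho)\le I(t,6Cr-\rho)$.

Suppose first that $\sigma\sqrt{t/6}<C_0\rho$, so that $R\asymp\rho$. With $U=B(y,\rho/(2\Lambda))$,
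$$W_{u,u'}(x,y)\ge\Lambda^{-1}\rho^{-d}P_u(x,U)\,P_{u'}(y,U).$$
Apply Lemma 10 to both factors, with $\varepsilon$ a sufficiently small constant.

Now suppose that $\sigma\sqrt{t/6}\ge C_0\rho$. Then $\sigma\sqrt{u/2}$ and $\sigma\sqrt{u'}$ are comparable to $R$, and Lemma 8 applies at both times. Let $x'\in B(y,R)$. Each of $p_{u/2}(x',\cdot)$ and $p_{u'}(y,\cdot)$ is at least $cR^{-d}$ on $B(y,2R)$, outside a set of measure at most $|B_R|/4$.

The pairs $(z,w)$ with $z\in B(y,R)$ and $|z-w|<\rho/\Lambda$ have measure $|B_R||B_{\rho/\Lambda}|$. On at least half of this measure, neither $z$ nor $w$ lies in the corresponding exceptional set. Hence $W_{u/2,u'}(x',y)\ge cR^{-d}$. By the semigroup property,
$$W_{u,u'}(x,y)\ge cR^{-d}P_{u/2}(x,B(y,R)),$$
and Lemma 10 finishes the proof. ∎

**Decomposition by the largest radius.** Take a system with $S=(0,N)$; its range may be unbounded. Define $H$ as in Section 1, with $\kappa=0$ and $s=0$ on $[N,\infty)$. Let $\nu(x)=\int J(x,y)dy$.

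Formula (2.7) with $S_1=\emptyset$ expresses $P_t$ as a sum of integrals of
$$e^{-t_0\nu}k_{v_1}e^{-t_1\nu}\cdots k_{v_m}e^{-t_m\nu}$$
over times and indices. For $m\ge1$, the smallest index is unique almost everywhere. Call it $v$, and let $u$ be the time of that jump. Summing the factors on its two sides gives
$$P_t=e^{-t\nu}+\int_0^N\!\!\int_0^t\bar P^v_u\,k_v\,\bar P^v_{t-u}\,du\,dv,\tag{5.1}$$
where $\bar P^v$ is the killed semigroup for $S_1=(v,N)$ and $S_2=(0,v]$.

The subsystem $(v,N)$ is non-trivial. It has range at most $s(v)$, variance $\sigma_v^2$ and rate function $I_v$. Put $R_v=(s(v)^2+t\sigma_v^2)^{1/2}$. By (5.1), the symmetry of $\bar P^v$, (2.6) and Proposition 11, for every sufficiently large constant $b$,
$$c\int_0^Nte^{-btv}R_v^{-d}e^{-I_v(t,\,br-s(v))}dv\le p_t(x,y)\le C\int_0^Nte^{-tv/b}R_v^{-d}e^{-I_v(t,\,r/b-s(v))}dv.$$
Put $B=b^2$. By (2.4), for $s\ge0$,
$$I_v(Bt,Br-s)\ge I_v(t,br-s),\qquad I_v(t,r/b-s)\ge I_v(t/B,r/B-s).$$
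So the left integral is at least $B^{-1}H(Bt,Br)$, and the right integral is at most $BH(t/B,r/B)$. This proves (1.4) for systems.

## 6. Proof of Theorem 1

Let $s$ and $\mu$ again be as in Section 1. By (1.1), there is a symmetric measurable $\theta(x,y)\in[0,1]$ with
$$J(x,y)=(1-\theta)\Lambda^{-1}j(\Lambda|x-y|)+\theta\Lambda j(|x-y|/\Lambda).$$
When $s(v)>0$, set
$$k_v(x,y)=s(v)^{-d}\Big[(1-\theta)\Lambda^{-1}\mathbf 1_{\{|x-y|<s(v)/\Lambda\}}+\theta\Lambda\mathbf 1_{\{|x-y|<\Lambda s(v)\}}\Big].$$
These kernels satisfy (2.1), and $\int k_v\,dv=J$ by (1.3).

If $\kappa=0$ and $\int j(|z|)dz<\infty$, then $\mu$ is finite. We then have a system, and Section 5 proves the theorem. In the remaining cases we approximate.

**The approximating systems.** Let $N_n=\mu((1/n,\infty))$. The $n$-th system uses the kernels $k_v$ for $v<N_n$. If $\kappa>0$, append an interval of length $\kappa n^2$, on which the radius is $1/n$ and the kernel is $n^dg\big(\frac{x+y}2,n(x-y)\big)$. Here, with $\bar a=a/\kappa$,
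$$g(x,z)=\frac{d+2}{|B_1|\sqrt{\det\bar a(x)}}\,\mathbf 1_{\{z\cdot\bar a(x)^{-1}z<1\}},\qquad\text{so that}\quad\int z\otimes z\;g(x,z)\,dz=\bar a(x).$$
All these systems satisfy (2.1), with $\Lambda$ replaced by a constant depending only on $d$ and $\Lambda$. Denote their forms, semigroups and functions $H$ by $\mathcal E_n$, $P^n_t$ and $H_n$.

**Convergence of the semigroups.** By Mosco's theorem [Mo], $P_t^n\to P_t$ strongly on $L^2$ provided that:

1. $\mathcal E_n(f)\to\mathcal E(f)$ for every $f$ in the domain of $\mathcal E$;
2. $\liminf\mathcal E_n(f_n)\ge\mathcal E(f)$ whenever $f_n\to f$ weakly in $L^2$, where $\mathcal E=\infty$ off its domain.

We check both conditions separately for the two parts of the form. The parts coming from $v<N_n$ are bounded forms that increase to the jump part of $\mathcal E$. Each is weakly lower semicontinuous, so both conditions hold for them.

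The appended interval contributes
$$\frac\kappa2\iint|D_nf(x,z)|^2g(x,z)\,dx\,dz,\qquad D_nf(x,z)=n\Big(f\big(x+\tfrac z{2n}\big)-f\big(x-\tfrac z{2n}\big)\Big).$$
For $f\in H^1$, we have $D_nf\to z\cdot\nabla f$ in $L^2(\mathbb R^d\times B_{\sqrt\Lambda})$. This gives condition 1.

For condition 2, pass to a subsequence on which the energies are bounded. We have $g\ge c$ for $|z|<\Lambda^{-1/2}$, and
$$\|D_nf(\cdot,mz)\|_2\le m\|D_nf(\cdot,z)\|_2\qquad(m=1,2,\dots).$$
So $D_nf_n$ is bounded in $L^2(\mathbb R^d\times B_{\sqrt\Lambda})$. It converges to $z\cdot\nabla f$ in distributions, hence weakly. Thus $f\in H^1$, and condition 2 follows from weak lower semicontinuity of the $L^2(g)$ seminorm.

**Convergence of $H_n$.** Each $v\in V$ lies in the index interval of the $n$-th system for large $n$, and these intervals are contained in $V$. By construction, for $v\in V$,
$$s_n(v)\to s(v),\qquad\sigma_{n,v}\to\sigma_v>0,\qquad\Theta_{n,v}\to\Theta_v\ \text{ locally uniformly}.$$
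Since $\Theta_{n,v}(\lambda)\ge\sigma_{n,v}^2\lambda^2/2$, the suprema defining $I_{n,v}(t,r-s_n(v))$ can be restricted to a fixed bounded interval. So the integrands of $H_n(t,r)$ converge pointwise to that of $H(t,r)$.

Choosing $\lambda=1/R_v$ and using (2.3) gives
$$R_v^{-d}e^{-I_v(t,\,r-s(v))}\le e^2R_v^{-d}e^{-r/R_v}\le Cr^{-d},$$
and the same bound holds for every $n$. By dominated convergence, $H_n(t,r)\to H(t,r)$ for $r>0$, with $H_n(t,r)\le Cr^{-d}$.

**Conclusion.** Integrate (1.4) for $P^n_t$ over a product of two disjoint compact sets, and let $n\to\infty$. It follows that, off the diagonal, the measure $P_t(x,dy)\,dx$ has a density satisfying (1.4).

It remains to show that the diagonal carries no mass. Put
$$\chi(\ell)=\frac\kappa{\ell^2}+\int\Big(1\wedge\frac{s^2}{\ell^2}\Big)\mu(ds).\tag{6.1}$$
This is the limit of the corresponding functions for the approximating systems. By Lemma 5, every cube $Q$ of diameter at most $\ell$ satisfies
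$$\langle P_t\mathbf 1_Q,\mathbf 1_Q\rangle\le C(t\chi(\ell))^{-d/2}|Q|.$$
In the cases under consideration, $\chi(\ell)\to\infty$ as $\ell\to0$. Summing over a partition of a fixed cube into small cubes shows that the diagonal has measure zero. ∎

## 7. Doubling kernels

### Proof of Theorem 3

Constants may now depend on $D$. Let $\chi$ be as in (6.1), and put $v_\ell=\mu((\ell,\infty))$ and $R_v=(s(v)^2+t\sigma_v^2)^{1/2}$. By Fubini's theorem, with constants depending only on $d$,
$$h(\ell)\asymp\chi(\ell),\qquad K(\ell)\asymp\ell^{-2}\sigma_{v_\ell}^2+\ell^dj(\ell).\tag{7.1}$$
Directly from the definitions,
$$v_\ell\le\chi(\ell)\le v+\ell^{-2}\sigma_v^2\quad\text{for all }v,\ell,\qquad\sigma_v^2\le\ell^2\chi(\ell)\quad\text{if }\ell\ge s(v).\tag{7.2}$$

**Lower bound for $H$.** Let $\ell\ge r$ and $v<v_\ell$. Then $s(v)>\ell$, so $I_v(t,r-s(v))=0$. Also $R_v^2\le s(v)^2e^{t\chi(\ell)}$ and $v\le\chi(\ell)$. By (1.3),
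$$H(t,r)\ge tj(\ell)\,e^{-(1+d/2)t\chi(\ell)}\qquad(\ell\ge r).\tag{7.3}$$

Next let $\ell$ be any number with $tK(\ell)\ge1$. By (7.1), for a constant $c_1\in(0,1)$, one of two alternatives holds.

* $t\ell^dj(\ell)\ge c_1$. By doubling, $\ell^{-d}e^{-r^2/\ell^2}\le Ctj(\ell\vee r)$. Apply (7.3) at $\ell\vee r$.
* $t\sigma^2_{v_\ell}\ge2c_1\ell^2$. For $v_\ell<v<v_\ell+c_1/t$, we have $s(v)\le\ell$ and $t\sigma_v^2\ge c_1\ell^2$. Hence $I_v(t,r-s(v))\le r^2/(2c_1\ell^2)$ and $R_v^2\le\ell^2e^{t\chi(\ell)}$. Integrate over these $v$.

In both cases $H(t,r)\ge c\,\ell^{-d}e^{-Ct\chi(\ell)-Cr^2/\ell^2}$. Together with (7.3), this gives
$$H(t,r)\ge cF_C(t,r).\tag{7.4}$$

**Upper bound for $H$.** Abbreviate $s=s(v)$ and $R=R_v$. Choose $\lambda=\min\{r/(2R^2),1/s\}$, with $1/0=\infty$. Then $t\Theta_v(\lambda)\le\lambda^2R^2\le\lambda r/2$, so
$$I_v(t,r-s)\ge\tfrac14\min\{r^2/R^2,\ r/s\}-1.\tag{7.5}$$

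Let $V_1$ be the set of $v\in V$ with $t\sigma_v^2\ge s^2$ and $rs\le R^2$. On $V_1$ the minimum in (7.5) equals $r^2/R^2$. Moreover, (7.1) and (7.2) give $tK(R)\ge c_2$ and $t\chi(R)\le tv+1$, for some $c_2=c_2(d)\in(0,1]$. Since $\int_0^\infty te^{-tv/2}dv=2$, the contribution of $V_1$ to $H(t,r)$ is at most
$$C\sup_{\ell:\ tK(\ell)\ge c_2}\ell^{-d}e^{-t\chi(\ell)/2-r^2/(4\ell^2)}.$$

On $V_2=V\setminus V_1$, either $t\sigma_v^2<s^2$ or $R^2<rs$. In both cases $s>0$ and $t\sigma_v^2\le(s\vee r)^2$. By (7.5), the integrand of $H$ is at most $Cte^{-tv}s^{-d}e^{-r/(4s)}$.

For integers $m\ge0$, consider the non-empty blocks $V_2\cap\{m\le tv<m+1\}$. Let $\ell_m\ge r$ be the infimum of $s(v)\vee r$ over the $m$-th block. By (7.2) and the continuity of $\chi$, we have $t\chi(\ell_m)\le m+2$. On this block, $r/s\ge\ell_m/s-1$. Doubling gives
$$\int s^{-d}e^{-\ell/(4s)}\mu(ds)\le j(\ell)+\sum_{i\ge0}e^{-2^i/4}j(2^{-i-1}\ell)\le Cj(\ell).$$
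So the contribution of $V_2$ is at most
$$C\sum_me^{-m}\,tj(\ell_m)\le C\sup_{\ell\ge r}\,tj(\ell)e^{-t\chi(\ell)/2}.$$
Altogether,
$$H(t,r)\le CF_c(t/c_2,r).\tag{7.6}$$

**Conclusion.** Apply Theorem 1 with $B=B_0\vee c_2^{-1}$. By (7.4) and (7.6),
$$cF_C(Bt,Br)\le p(t,x,y)\le CF_c\big(t/(Bc_2),\,r/B\big).$$
By doubling and the monotonicity of $h$, replacing $r$ by $Br$ or $r/B$ changes the first supremum in (1.5) by at most a constant factor. The set $\{\ell:tK(\ell)\ge1\}$ increases with $t$, and $t/(Bc_2)\le t\le Bt$. The remaining dilations are absorbed in the parameter $\alpha$ and the multiplicative constants. ∎

### Proof of Corollary 4

Let $j$ be the right-continuous version of $r^{-d}/\psi(r)$. By (1.2), it is doubling and comparable to $r^{-d}/\psi(r)$, so Theorem 3 applies.

The function $\Phi$ is continuous and non-decreasing. It satisfies (see [BKKL1, Section 2.1])
$$\Phi\le\psi,\qquad c\,b^{\beta_1}\le\Phi(b\ell)/\Phi(\ell)\le b^2\quad(b\ge1).$$
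By definition $K$ is a constant multiple of $1/\Phi$, and (1.2) gives $\int_{|z|\ge\ell}j(|z|)dz\le C/\psi(\ell)$. Put $R=\Phi^{-1}(t)$. Then
$$th(\ell)\asymp tK(\ell)\asymp\Phi(R)/\Phi(\ell).$$
In particular $th(\ell)\ge c(R/\ell)^{\beta_1}$ for $\ell\le R$. So for each fixed $\alpha>0$,
$$\ell^{-d}e^{-\alpha th(\ell)/2}\le CR^{-d}\qquad\text{for all }\ell>0.\tag{7.7}$$

The set $\{\ell:tK(\ell)\ge1\}$ is contained in $(0,CR]$. It contains the point $cR$ for a small constant $c$, and $th(cR)\le C$. By (7.7), the second supremum in (1.5) therefore lies between
$$cR^{-d}e^{-Cr^2/R^2}\qquad\text{and}\qquad CR^{-d}e^{-cr^2/R^2}.$$

The first supremum in (1.5) is at most $tj(r)$. It is also at most $CR^{-d}$, by (7.7) and the bound $j(\ell)\le C\ell^{-d}h(\ell)$. For $r\ge R$ it is at least $c\,tj(r)$. For $r\le R$, the second supremum is already at least $cR^{-d}$.

This proves (1.6) almost everywhere. Since $p$ is continuous [BKKL1, Theorem 1.2] and $\psi$ is doubling, (1.6) holds everywhere after adjusting the constants. ∎
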